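\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbf{C}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[First integrals of homogeneous equations]{First integrals of homogeneous differential equations with single-valued solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 2020 34M55, 34M45, 32M25, 14C20}

\begin{abstract}
Each of Chazy's homogeneous third-order equations has either a first integral or solutions with a natural boundary. We prove a result of this kind for equations of every order. If the solutions of a quasihomogeneous rational vector field, in any dimension, are single-valued and have at most countably many singularities other than poles, then there is a rational first integral, either autonomous or of the form $f-t$. No assumption is made on the singular points of the vector field, on its Kowalevski exponents or on the growth of its solutions.
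\end{abstract}
\maketitle

\section{Introduction}

Painlev\'e's method for finding the algebraic differential equations with single-valued solutions starts by degenerating an equation to one that is invariant under a rescaling of time and of the unknowns. In order three, this led Chazy~\cite{chazy} to the equations
$$\phi'''=a_3\phi^4+a_2\phi^2\phi'+a_1(\phi')^2+\delta\phi\phi''.$$
Guillot~\cite{guillot-chazy} went through the equations of Chazy's list and described their geometry. They fall into two classes. The equations Chazy~XII with $k\geq 7$ have solutions with a natural boundary and no first integral. All the others have a polynomial first integral, whose level surfaces are described by the theorem of Guillot and Rebelo~\cite{gui-reb}. These integrals are found one at a time, by computation; those of Chazy~IX and Chazy~X have weights $10$ and $12$.

The expectation that meromorphic solutions come with algebraic first integrals goes back to Kowalevski's work on the top~\cite{kow}. The general results of Yoshida~\cite{yoshida} and of Adler and van Moerbeke~\cite{avm} go in the opposite direction, from integrability to conditions on the solutions. In the direction that concerns us there are the classification of Ghys and Rebelo in dimension two~\cite{ghys-reb} and, in dimension three, the classification of several families of quadratic vector fields by Guillot~\cite{guillot-fourier,guillot-sigma} and the results of Rebelo and Reis on vector fields with meromorphic solutions~\cite{reb-reis}. In~\cite[\S1]{guillot-sigma}, Guillot suggests that in dimension three only the vector fields of Halphen type may lack an algebraic first integral. All these works depend on the dimension being small. Here we treat every dimension.

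Let $M$ be an irreducible complex algebraic variety of positive dimension with an algebraic action of $\C^*$; for instance, $\C^n$ with weights assigned to its coordinates. A rational function $f$ is \emph{quasihomogeneous} of weight $m$ if $f(\mu\cdot a)=\mu^mf(a)$. A rational vector field $V$ is \emph{quasihomogeneous} if, for some integer $w\neq0$ (its weight), it maps the functions of weight $m$ to functions of weight $m+w$, for every $m$. Its local flow then satisfies
\begin{equation}\label{scaling}\phi_t(\mu\cdot a)=\mu\cdot\phi_{\mu^wt}(a).\end{equation}
A solution is \emph{single-valued with countably many singularities} if it extends meromorphically to the complement of a closed countable subset of $\C$. This includes the solutions that are meromorphic in all of $\C$. Our main result is the following.

\begin{thm}\label{main} Let $V$ be a quasihomogeneous rational vector field on $M$. Suppose that, for a set of initial conditions that is not of measure zero, the solutions of $V$ are single-valued with countably many singularities. Then there is a non-constant quasihomogeneous rational function $f$ on $M$ such that either
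\begin{itemize}
\item $V\cdot f=0$, so that $f$ is a first integral, or
\item $V\cdot f=1$, so that $f-t$ is a first integral.
\end{itemize}
\end{thm}

Thus, if a semicomplete quasihomogeneous vector field has no such integral, almost all of its solutions are defined in domains with uncountable complement, as happens for Chazy~XII. We mention two consequences. The second one concerns equations without any homogeneity.

\begin{cor}\label{cor:poly} Let $V$ be a polynomial vector field on $\C^n$ as in Theorem~\ref{main}, with $w$ and the weights of the coordinates positive. Then $V$ has an invariant algebraic hypersurface. If no monomial has weight $w$, then $V$ has a non-constant polynomial first integral.
\end{cor}

\begin{cor}\label{cor:simp} Let $V$ be a polynomial vector field on $\C^n$ whose solutions are meromorphic in $\C$. Assign integer weights to the coordinates. If the quasihomogeneous component of highest weight of $V$ has non-zero weight, it satisfies the conclusion of Theorem~\ref{main}.
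\end{cor}

For example, the condition on monomials in Corollary~\ref{cor:poly} holds for every equation $\phi^{(n)}=P(\phi,\ldots,\phi^{(n-1)})$, with $P$ a polynomial, that is invariant under $\phi(t)\mapsto\mu^p\phi(\mu t)$ for some integer $p\geq2$.

The statement of Theorem~\ref{main} is sharp in the following respects. Chazy~XII shows that countability cannot be dropped, and a constant vector field on a simple Abelian variety $A$ shows that quasihomogeneity cannot be dropped. The second alternative is needed in every dimension. Indeed, if $v\neq0$ is a constant vector field on $A$ whose flow has period $2i\pi$, then $zv-z^2\partial/\partial z$ is a vector field on $A\times\C$ with single-valued solutions, one finite singularity for each, and no autonomous rational first integral. (We do not know whether, in dimension greater than one, the second alternative is needed when the solutions are meromorphic in $\C$.) Finally, one cannot ask for a second integral. The system $x'=y$, $y'=6x^2+s$, $s'=u$, $u'=0$ is quasihomogeneous, and on the non-zero levels of $u$ it is Painlev\'e's first equation.\\

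The proof combines value distribution theory with a count of jets. An essential singularity of the solutions gives a way of measuring linear systems in which differentiation costs almost nothing. This is a form of McQuillan's tautological inequality~\cite{mcq}. In Section~\ref{sec:lin} we show that, for such a measure, the linear systems with the largest vanishing orders produce a fibration \emph{that is preserved by the vector field}. The fibration comes from the differentiation argument of Ein, K\"uchle and Lazarsfeld~\cite{ekl}, used as in~\cite{hk}. The work consists in constructing a large linear system on its base and deducing the invariance. In Section~\ref{sec:min} we show that a counterexample $M$ of least dimension, and its square, preserve no fibration other than the obvious ones. In Section~\ref{sec:end} we reach a contradiction by looking at a Wronskian along the diagonal of $M\times M$. We have taken this last idea from OpenAI's proof of the non-vanishing conjecture for canonical bundles~\cite{openai}, in the form with Wronskians given by Cao and P\u{a}un~\cite{cp}. We use no theorem from these two works, and no reduction of singularities of vector fields.

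\section{The geometry of linear systems}\label{sec:lin}

In this section $K$ is the function field of a variety of dimension $n$ with an action of a torus $G$, and $V_1,\ldots,V_p$ are rational vector fields, each preserved by $G$ up to constant factors. Subfields contain $\C$, and their \emph{dimension} is their transcendence degree. A \emph{linear system} is a non-zero finite-dimensional $\C$-subspace of $K$. We consider linear systems up to multiplication by a rational function, and so identify them with spaces of sections of line bundles.

\subsection*{Degrees} \emph{We measure line bundles in such a way that differential forms and the poles of the vector fields have small degree.}
A \emph{tower} is a sequence $Y_0\leftarrow Y_1\leftarrow\cdots$ of smooth projective $G$-equivariant models of $K$, with effective divisors $D_l$ on $Y_{l+1}$, such that contraction with each $V_j$ maps the pull-back of $\Omega_{Y_l}$ into $\cO(D_l)$. A \emph{degree of cost} $c\geq0$ on the tower is a family of real linear forms $\deg$ on the numerical classes of line bundles on the $Y_l$, compatible with pull-backs and non-negative on effective divisors, such that
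\begin{equation}\label{cost}\deg D_l\leq c,\qquad \deg\cM\leq mc\ \text{ for every invertible subsheaf }\cM\subset\Omega_{Y_l}^{\otimes m}.\end{equation}
When degrees are added, their costs are added.

The \emph{height} $h(U)$ of a linear system $U$ is the infimum of $\deg\cL$ over all $l$ and all $\cL$ with $U\subset H^0(Y_l,\cL)$. On a given $Y_l$, the best $\cL$ is the one for which $U$ has no fixed divisor. Hence $h(UW)=h(U)+h(W)$. Let $\ord U$ be the largest order of vanishing of a non-zero element of $U$ at a general point. If $W$ is contained in a subfield $K'\neq\C$, let $\jet W$ be the largest $J$ such that $W$ generates the $J$-jets at a general point of a model \emph{of $K'$}. Both $\ord$ and $\jet$ are superadditive under products, and $\dim U\leq(\ord U+1)^n$. The \emph{width} of the degree is
$$\lambda=\sup\{\ord U/h(U)\;:\;\dim U\geq2\}.$$
For the rest of this section we suppose that $\lambda$ is finite and that $c\lambda\leq A$. The constants implicit in $\lesssim$ depend only on $n$ and $A$. A subfield $K'\neq\C$ is \emph{$\kappa$-full} if it contains a system $W$ with $\dim W\geq2$ and $\jet W\geq\kappa\lambda h(W)$. We will prove:

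\begin{prop}\label{full} There is a $\kappa$-full subfield, algebraically closed in $K$, that is preserved by $G$ and by all the $V_j$. Here $\kappa>0$ depends only on $n$ and $A$.
\end{prop}

\subsection*{Determinants} \emph{A vector-valued system whose dimension is large compared with its rank has a determinant that generates many jets.}
Let $K'$ be a subfield of dimension $b\geq1$, and let $S\neq0$ be a finite-dimensional $\C$-subspace of a $K'$-vector space. Its \emph{rank} $\rho$ is the dimension of its $K'$-span. Choose a basis $e_1,\ldots,e_\rho$ of this span within $S$. The determinants of $\rho$ elements of $S$ span a linear system $\det S\subset K'$. Fix a general point of a model of $K'$. For an integer $t\geq1$, let $S(t)\subset S$ consist of the elements whose coordinates vanish there to order at least $t$.

\begin{lemma}\label{det} $\jet(\det S)\geq t^{1-b}\dim(S/S(t))-\rho$.
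\end{lemma}
\begin{proof} Take local coordinates $u_1,\ldots,u_b$. Order the terms $u^\beta e_i$ first by $\beta$, in the graded lexicographic order, and then by $i$. Let $A_i$ be the set of $\beta$ with $|\beta|<t$ such that $u^\beta e_i$ is the lowest term of an element of $S$. Then $0\in A_i$ and $\sum|A_i|=\dim(S/S(t))$.

A non-zero polynomial of degree $j$ has at most $jt^{b-1}$ zeroes in $\{0,\ldots,t-1\}^b$. Hence none of degree at most $j_i=\lceil t^{1-b}|A_i|\rceil-1$ vanishes on $A_i$. Equivalently, the monomials with exponents in $A_i$ generate the $j_i$-jets at $(1,\ldots,1)$. Those with exponents in $A_1+\cdots+A_\rho$ therefore generate the $J$-jets, for $J=\sum j_i$. Choose a subset $B$ of this sum such that the matrix $(\beta^\gamma)_{\beta\in B,|\gamma|\leq J}$ is invertible.

The determinant of elements with lowest terms $u^{\beta_i}e_i$ has lowest monomial $u^{\sum\beta_i}$, since its coefficient is a triangular determinant. So each $\beta\in B$ is the lowest exponent of some $g_\beta\in\det S$. The coefficient of $\prod_{\beta\in B}u^\beta$ in $\det((u\,\partial/\partial u)^\gamma g_\beta)$ is non-zero. Thus $\det S$ generates the $J$-jets at a general point.
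\end{proof}

We say that $S$ has \emph{slope at most} $\mu$ if $h(\det S')\leq\mu\rk S'$ for every non-zero subspace $S'\subset S$.

\begin{lemma}\label{slope} Let $S$ have slope at most $\mu$, and let $t=\lfloor2\lambda\mu\rfloor+1$ and $q=\dim S/\rk S$. Then $q\leq2t^b$. Moreover, there are $W\subset K'$ and $\rho\geq1$ with
$$h(W)\leq\rho\mu,\qquad \jet W\geq\rho\left(\tfrac12qt^{1-b}-1\right).$$
\end{lemma}
\begin{proof} Replacing $S$ by a subspace, we may suppose that no subspace has a larger ratio $q$. Let $\rho=\rk S$ and $W=\det S$. Completing a maximal $K'$-independent subset of $S(t)$ to a basis, we get
$$t\rk S(t)\leq\ord W\leq\lambda\rho\mu.$$
So $\rk S(t)\leq\rho/2$ and $\dim S(t)\leq q\rho/2$. Hence $q\rho/2\leq\dim(S/S(t))\leq\rho t^b$. We conclude by Lemma~\ref{det}.
\end{proof}

Suppose that $S$ lies in $E$, for a $K'$-vector space $E$ with $E\otimes_{K'}K\subset\Omega_K^{\otimes j}$, and that its elements are sections of $\cL\otimes\Omega_{Y_l}^{\otimes j}$. For $S'\subset S$ of rank $\rho$, the system $\det S'$ consists of sections of $\cL^\rho\otimes\cM$, for a saturated rank one subsheaf $\cM$ of $\Omega_{Y_l}^{\otimes j\rho}$. By~(\ref{cost}),
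\begin{equation}\label{tensor}S\text{ has slope at most }\deg\cL+jc.\end{equation}

Let now $W\subset K'$ be a space of sections of $\cL$ on $Y_l$, with $h=\deg\cL$ and $\lambda h\geq1$. Filter $W\otimes W$ by the order of vanishing along the diagonal of $Y_l\times Y_l$. The $j$-th graded piece $S_j$ is a subspace of $\Sym^j\Omega_{K'}$ formed by sections of $\cL^2\otimes\Sym^j\Omega_{Y_l}$. It is zero for $j>\lambda h$. By~(\ref{tensor}) it has slope $\lesssim h$, so by Lemma~\ref{slope},
\begin{equation}\label{diag}\sum_{j<m}\dim S_j\lesssim m^b(\lambda h)^b.\end{equation}

\subsection*{Wronskians} \emph{If a system has small vanishing orders along the fibers of a fibration, its determinant has controlled height.}
Let $K'$ be algebraically closed in $K$, of dimension $b\geq1$. It defines a rational fibration of any smooth projective model $Y$ of $K$. Let $\mathcal N\subset\Omega_Y$ be the saturated conormal sheaf of the fibers, $\cK=\det\mathcal N$ and $\mathcal Q=\Omega_Y/\mathcal N$. Outside a set of codimension two, which we may ignore, these are vector bundles.

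Let $W\subset K'$ be a space of sections of $\cL_W$ with $\jet W\geq J\geq1$, and let $r=\binom{J+b}{b}$. Within the bundle of $J$-jets of $\cL_W$, the system $W$ generates a subsheaf of rank $r$. Its graded pieces are subsheaves of full rank of the $\cL_W\otimes\Sym^j\mathcal N$. Taking determinants, the $r\times r$ minors of the matrix of $J$-jets of $W$ on the base are sections, not all zero, of
\begin{equation}\label{wronsk}\cL_W^r\otimes\cK^{rJ/(b+1)}.\end{equation}
If $Y=Y_l$, it follows that $-\deg\cK\leq(b+1)\deg\cL_W/J$.

Let $U\subset H^0(Y_l,\cL)$ have rank $\rho$ over $K'$, and suppose that its restriction to a general fiber has $\ord\leq a$. Within the bundle of $a$-jets \emph{along the fibers}, $U$ generates a subsheaf of rank $\rho$, with graded pieces in the $\cL\otimes\Sym^j\mathcal Q$. These jets are $K'$-linear. Hence $\det U$ is a space of sections of $\cL^\rho\otimes\cM$ for some invertible $\cM\subset\mathcal Q^{\otimes m}$ with $m\leq\rho a$. Since $\mathcal Q\otimes\cK\subset\Omega_{Y_l}^{b+1}$, we have $\deg\cM\leq m((b+1)c-\deg\cK)$.

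Combining the two estimates, if $W=\det U$ has no fixed divisor in $\cL_W$ and $\jet W\geq J$, then
\begin{equation}\label{boot}\deg\cL_W\leq\rho\deg\cL+(b+1)\rho a\left(c+\frac{\deg\cL_W}{J}\right).\end{equation}

\subsection*{The fibration} \emph{There is a full subfield preserved by $G$.}
For an irreducible variety $Y$ in a projective space, let $U$ be its system of linear forms and let $\tau(Y)=\sup_k\ord(U^k)/k$. In this subsection $\deg Y$ is the projective degree. The next lemma follows~\cite{ekl,hk}.

\begin{lemma}\label{ekl} If $1\leq\dim Y\leq n$, there is a canonical rational fibration of $Y$ whose general fiber $F$ has codimension $b\geq1$ and satisfies
$$\deg Y\geq(2^{-n-1}\tau(Y))^b\deg F.$$
\end{lemma}
\begin{proof} For very general $x\in Y$ and $0<t<\tau(Y)$, let $B_t(x)$ be the set of common zeroes of all the $g\in U^k$, $k\geq1$, with $\ord_xg>kt$. It is a proper subset of $Y$ that contains $x$ and increases with $t$. Consider its dimension at $x$ for $t=2^{-j}\tau(Y)$, $1\leq j\leq n+1$. Two consecutive values coincide. Take the first such pair, $t=2a$ and $t=a$, and let $F$ be a component of $B_a(x)$ through $x$ having this dimension. It is also a component of $B_{2a}(x)$.

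We claim that if $g\in U^k$ and $\ord_xg>2ka$, then $g$ has order greater than $ka$ along $F$. After a finite base change, $F$ and $g$ vary with $x$ in algebraic families. A derivative of $g$ with respect to $x$ of order at most $ka$ has order greater than $ka$ at $x$, and so vanishes on $F$. The varieties $F$ sweep out $Y$, so the directions of the parameter $x$ span the normal space to the total space of their family at a general point. This proves the claim.

Consequently $B_a(y)\subset B_{2a}(x)$ for $y\in F$. A very general $y\in F$ is a very general point of $Y$, and near it $B_{2a}(x)$ coincides with $F$. Comparing dimensions, $B_a(y)$ also coincides with $F$ near $y$. So, for very general $y$, the set $B_a(y)$ has only one component $F_y$ through $y$, and $F_y=F_x$ for very general $y\in F_x$. These are the fibers of our fibration.

Finally, $B_{2a}(x)$ is cut out by forms of some common degree $k$ having order greater than $ka$ along $F$. By B\'ezout's theorem~\cite[\S12.3]{fulton}, $k^b\deg Y\geq(ka)^b\deg F$.
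\end{proof}

Take a system with $\ord U\geq\lambda h(U)/2>0$. Multiply a large power of it by a fixed system that contains $1$ and generates $K$, and enlarge the product to a complete system of almost the same height. Line bundles on $Y_l$ can be $G$-linearized. Dividing by an eigenvector, we get a $G$-invariant system $U$ that maps birationally onto a projective variety $Y$ with
$$\lambda h/3\leq\tau\leq\lambda h,\qquad\text{for }h=h(U),\ \tau=\tau(Y).$$

Let $\eta=1/(8(n+1)!)$, $\delta_0=1$ and $\delta_{b+1}=\delta_b(2^{-n-1}\eta\delta_b)^n$. Consider the $G$-equivariant rational fibrations of $Y$ whose general fiber $F$, of codimension $b$, satisfies $\deg Y\geq\delta_b\tau^b\deg F$. The map to a point is one of them. Choose one with $b$ maximal. Then
$$\tau(F)\leq\eta\delta_b\tau.$$
Otherwise we could apply Lemma~\ref{ekl} to the generic fiber; being canonical, the resulting fibration would give an equivariant fibration of $Y$ contradicting the maximality of $b$. In particular $b\geq1$. Let $K'$ be the function field of the base.

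Let $k$ be large, $\rho$ the rank of $U^k$ over $K'$, and $W=\det U^k$. The numbers $\dim U^k$ and $\rho$ are the Hilbert functions of $Y$ and $F$, so $\dim U^k\geq\rho\delta_b(k\tau)^b/(2\,n!)$. For $t=\lfloor k\tau\rfloor+1$ we have $U^k(t)=0$, and Lemma~\ref{det} gives
$$J=\jet W\geq\rho\delta_bk\tau/(4\,n!).$$
We may apply~(\ref{boot}) to $U^k$ with $a=k\eta\delta_b\tau$. By the choice of $\eta$ we have $(b+1)\rho a/J\leq1/2$, and also $ac\leq Akh$. Hence $h(W)\lesssim\rho kh$, while $\jet W\gtrsim\rho k\lambda h$. The field $K'$ is $\kappa$-full for some $\kappa\gtrsim1$.

\subsection*{Invariance} \emph{Adjoining the derivatives of the elements of a full subfield gives a full subfield.}
Let $K'$ be $\kappa$-full with $\kappa\gtrsim1$, of dimension $b$. Let $V$ be one of the $V_j$ and let $K''=K'(V\cdot K')$, of dimension $b+e$. Taking powers, we find $W\subset K'$ made of sections of a bundle $\cL$ on some $Y_l$, of arbitrarily large degree $h$, with $\dim W\gtrsim(\lambda h)^b$. Let $m=\lfloor\lambda h\rfloor$ and let $S=\bigoplus_{j\leq m}S_j$ be the graded space of $W\otimes W$ considered above. Then $\dim S\gtrsim(\lambda h)^{2b}$.

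In terms of a transcendence basis $u_1,\ldots,u_b$ of $K'$, the elements of $S$ are polynomials of degree at most $m$ in $du_1,\ldots,du_b$, with coefficients in $K'$. The point $\xi=(V\cdot u_1,\ldots,V\cdot u_b)$ is the generic point of a subvariety of dimension $e$ of the affine $b$-space over $K'$. Its conormal space $E$ at $\xi$ has dimension $b-e$ over $K''$.

Filter $S$ by the order of vanishing at $\xi$, which is the order along this subvariety. The $i$-th graded piece $S^i$ lies in $\Sym^iE$. The sum of the ranks of the $S^i$ over $K''$ is thus at most $(m+1)^{b-e}$. For some $i$,
$$\dim S^i/\rk S^i\gtrsim(\lambda h)^{b+e}.$$
The leading form at $\xi$ of $\sum\sigma_j$ is a linear combination of the tensors obtained by contracting each $\sigma_j$ with $V$, $j-i$ times. It is therefore a section of $\cL^2(mD_l)\otimes\Sym^i\Omega_{Y_{l+1}}$. By~(\ref{tensor}), $S^i$ has slope at most $2h+2mc\lesssim h$. For large $h$, Lemma~\ref{slope} shows that $K''$ is $\kappa'$-full with $\kappa'\gtrsim1$.

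If $K'$ is preserved by $G$, so is $K''$, and passing to the algebraic closure within $K$ does not change $\jet W$. Starting from the field of the previous subsection, after at most $n$ enlargements we reach a field preserved by every $V_j$. This proves Proposition~\ref{full}.

\section{The geometry of a minimal counterexample}\label{sec:min}

Suppose that Theorem~\ref{main} is false, and let $(M,V)$ be a counterexample of least dimension $d$, with function field $K$. We may suppose that the action is effective and that $w>0$. Then $K=\C(P)(z)$, with $P$ smooth and projective, $\C(P)$ the field of functions of weight zero, and $z$ of weight one.

A subfield preserved by $\C^*$ is generated by its quasihomogeneous elements: if it contains $f$, it contains the normalized coefficients of $f(\mu\cdot a)$ as a rational function of $\mu$. In particular, $V$ has no non-constant rational first integral. Therefore the Wronskian with respect to $V$ of $\C$-independent elements of $K$ is non-zero, and the solution through a very general point is Zariski dense. Also $d\geq2$, since for $d=1$ the function $V\cdot z^{-w}$ is constant.

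\subsection*{Quotients} \emph{Only the obvious fibrations of $M$ and of $M\times M$ are invariant.}
A subfield $K'\neq\C$ preserved by $V$ and $\C^*$ defines a quasihomogeneous vector field whose solutions are the images of those of $V$. It is again a counterexample, so it has dimension $d$. Equivalently, call a distribution on $M$ \emph{invariant} if it is preserved by $V$ and $\C^*$ and is the tangent distribution of the fibers of a rational map. Then the only invariant distributions are $0$ and $TM$.

On $M\times M$ we have the torus $G=(\C^*)^2$, the two copies $V_1,V_2$ of $V$ and the two copies $K_1,K_2$ of $K$.

\begin{lemma}\label{product} The only algebraically closed subfields of $\C(M\times M)$, in the relative sense, that are preserved by $G$, $V_1$ and $V_2$ are $\C$, $K_1$, $K_2$ and $\C(M\times M)$.
\end{lemma}
\begin{proof} Let $\pi:M\times M\dashrightarrow B$ be given by such a field and let $\mathcal G=\ker d\pi\subset T_1\oplus T_2$. On a general slice $M\times\{y\}$ the distribution $\mathcal G\cap T_1$ is invariant. If it equals $T_1$, the field lies in $K_2$ and is $\C$ or $K_2$. The same holds with the factors exchanged. It remains to exclude the case $\mathcal G\neq0$, $\mathcal G\cap T_1=\mathcal G\cap T_2=0$.

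The projection of $\mathcal G$ to $T_2$ is constant along the orbits of $V_1$. Since $V$ has no first integral, it depends only on $y$. It is tangent to the fibers of the map that sends $y$ to the closure of $\pi(M\times\{y\})$, so it is a non-zero invariant distribution. Hence $\mathcal G$ has rank $d$, and near a general point $(x,y)$ both $\pi(\cdot,y)$ and $\pi(x,\cdot)$ are local isomorphisms.

The local flow induced by $V_1$ on $B$ is $\pi(\phi_t(x),\cdot)\circ\pi(x,\cdot)^{-1}$. For each small $t$ this is a germ of an algebraic map, and hence so is its conjugate $\phi_t$ under $\pi(\cdot,y)$. Fix $t\neq0$ and vary $\mu$ in~(\ref{scaling}). We find that the solutions through an open set are algebraic curves, which contradicts their Zariski density.
\end{proof}

\subsection*{An isolated singularity} \emph{The solutions have an isolated essential singularity that depends holomorphically on the initial condition.}
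Let $Y_0=P\times\CP^1$ and
$$\mathcal D=\{(s,a)\in\C\times\C^{d+1}:|s|>\tfrac12,\ |a_0|,\ldots,|a_d|<3\}.$$

\begin{lemma}\label{family} There is a meromorphic map $\Phi:\mathcal D\dashrightarrow Y_0$ such that
\begin{itemize}
\item the $\partial\Phi/\partial a_i$ span the tangent space at a general point;
\item $V\circ\Phi=u\,\partial\Phi/\partial a_0$, with $u$ a constant multiple of $(se^{a_0})^{\pm1}$;
\item the curve $\Phi(\cdot,0)$ is Zariski dense and does not extend to $s=\infty$.
\end{itemize}
\end{lemma}

We use three classical results, in which $T$ is a polydisc and $\Delta$ a disc.
\begin{itemize}
\item (Sadullaev--Chirka~\cite{sc}.) Let a function be holomorphic on $T\times\Delta$. Suppose that, for $a$ in a non-pluripolar set, it extends holomorphically to the complement of a polar set in $\{a\}\times\C$. Then it extends holomorphically to the complement of a closed pluripolar subset of $T\times\C$.
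\item (Levi, see~\cite{siu}.) Let a function be holomorphic near $T\times\partial\Delta$. If it extends meromorphically to $\{a\}\times\Delta$ for $a$ in a set that is not of measure zero, it extends meromorphically to $T\times\Delta$. Meromorphic functions also extend from Hartogs figures.
\item (Oka--Nishino, see~\cite[Ch.~4]{nishino}.) Let a closed subset of $T\times\Delta$ have pseudoconvex complement and stay away from $T\times\partial\Delta$. If its fibers over a non-pluripolar set are finite, it is an analytic hypersurface.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{family}] Let $M^0$ be a smooth affine open set where $V$ is regular. Let $E\subset M^0$ be the set of initial conditions whose solutions are Zariski dense and single-valued with countably many singularities. Such a solution is not rational. Its singular set in the Riemann sphere is non-empty, compact and countable, and so has an isolated point. Choose a disc $\Delta$ in the sphere containing this singularity and no other, and a path from $0$ to $\partial\Delta$, such that the solution stays in $M^0$ along the path and along $\partial\Delta$.

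These choices can be made from a countable list. Shrinking $E$ to a subset that is still not of measure zero, we may suppose that they are the same for all $a\in E$, that $E$ lies in a polydisc $T$, and that $\phi_t(a)$ continues holomorphically along them for all $a\in T$. The continuation around $\partial\Delta$ closes up for $a\in E$, hence for all $a\in T$.

Apply the theorem of Sadullaev and Chirka to the principal parts of the Laurent series of the coordinates of $\phi$ on $\partial\Delta$. It follows that $\phi$ extends holomorphically to the complement of a closed pluripolar set $\Sigma_0\subset T\times\Delta$. Let $\Sigma\subset\Sigma_0$ be the set of points to which $\phi$ does not extend meromorphically. By extension from Hartogs figures, the complement of $\Sigma$ is pseudoconvex.

For almost every $a\in E$ the fiber of $\Sigma_0$ over $a$ is polar. Every point of $\Delta$ other than the singularity then lies in a rational disc that does not contain the singularity and whose boundary misses this fiber. Apply Levi's theorem to the countably many products of a rational polydisc in $T$ and a rational disc in $\Delta$. We find that, for almost every $a\in E$, the fiber of $\Sigma$ is just the singularity. By the theorem of Oka and Nishino, $\Sigma$ is the graph of a holomorphic map $t_0:T\to\Delta$.

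Take coordinates $a'=(a_1,\ldots,a_d)$ on a small polydisc centered at a point of $E$, on which $t_0$ is either finite or identically infinite. Let $\Phi(s,a)=\phi_t(a')$, where $t=t_0(a')+\delta/(se^{a_0})$ in the first case and $t=se^{a_0}/\delta$ in the second, with $\delta$ small.
\end{proof}

\subsection*{A degree of cost zero} \emph{The growth of the solutions at their singularity gives a degree for which some functions have large weight and comparatively small height.}
Let $H$ be the sum of a very ample divisor from $P$ and of $\{z=\infty\}$, and let $x\in\C(P)$ be a non-constant section of $H$. Let $f_1,\ldots,f_R$ be the monomials of degree at most $k$ in $x$ and $z$, so that $R=\binom{k+2}{2}$. Their Wronskian
$$g_k=\det(V^{j-1}\cdot f_i)$$
is non-zero and quasihomogeneous, of weight $w_k\geq R(R-1)/2$.

We build a tower over $Y_0$ by equivariant blow-ups and resolutions of singularities. We require that the fractional ideal $\cO+V\cdot\cO$ of $Y_l$ generates an invertible sheaf $\cO(D_l)$ on $Y_{l+1}$, and that $g_k:Y_k\to\CP^1$ is a morphism. Let $Z_k$ be the polar divisor of $g_k$ on $Y_k$.

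\begin{prop}\label{alpha} There is a degree $\alpha$ of cost zero on this tower with $\alpha(H)=1$ and $\alpha(Z_k)\leq kR$.
\end{prop}
\begin{proof} Line bundles on $\mathcal D$ are trivial. Let $F$ be a vector of holomorphic homogeneous coordinates of $\Phi$ in the embedding given by $H$, without common divisor. Write $\langle\cdot\rangle_{r,\rho}$ for the mean on the torus $|s|=r$, $|a_i|=\rho$, and let $T(r,\rho)=\langle\log\|F\|\rangle_{r,\rho}$. For holomorphic $g\not\equiv0$, the mean of $\log|g|$ increases with $\rho$ and is convex in $\log r$. Hence, uniformly for $\rho\in[1,2]$,
\begin{equation}\label{jensen}\langle\log|g|\rangle_{r,\rho}\geq-O(\log r).\end{equation}

Up to $O(\log r)$, $T(r,1)$ is at least the characteristic function of $\Phi(\cdot,0)$, so $T(r,1)/\log r\to\infty$. For each large $r$ we can choose $\rho\in[1,\frac32]$ such that $T(r,\rho')\leq2T(r,\rho)$ for $\rho'=\rho+1/T(r,\rho)$; otherwise, iterating $\rho\mapsto\rho'$ would make $T(r,\frac32)$ infinite. From now on $T$ and $\langle\cdot\rangle$ refer to this $\rho$.

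Nevanlinna's lemma on the logarithmic derivative~\cite[Lemma~2.3]{hayman} says that, for $g$ meromorphic in one variable with $g(0)\neq0,\infty$ and $1\leq\rho<\rho'\leq2$, the mean of $\log^+|g'/g|$ on the circle of radius $\rho$ is at most a constant times
$$1+\log^+T_g(\rho')+\log^+\log^+|g(0)|^{-1}+\log(\rho'-\rho)^{-1}.$$
Apply it, in the variable $a_i$, to $g=f\circ\Phi=Q_1(F)/Q_0(F)$, where $f\in K^*$ and $Q_0,Q_1$ are forms of the same degree. By Zariski density, the $Q_j(F)$ do not vanish identically on $\{a_i=0\}$. Jensen's formula and~(\ref{jensen}), on this hypersurface, show that the means of $T_g(\rho')$ and $\log^+|g(0)|^{-1}$ over the other variables are $O(T)$. By the concavity of the logarithm,
\begin{equation}\label{logder}\langle\log^+|g^{-1}\partial g/\partial a_i|\rangle=O(\log T).\end{equation}
On any $Y_l$, finitely many forms $df/f$, each taken where it is regular, generate the cotangent bundle. Therefore, for any Hermitian metric on $Y_l$,
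\begin{equation}\label{taut}\langle\log^+\|\partial\Phi/\partial a_i\|\rangle=o(T),\qquad\langle\log^+\|V\circ\Phi\|\rangle=o(T).\end{equation}

For a Hermitian line bundle $\cL$ on $Y_l$, let $e$ be a holomorphic frame of $\Phi^*\cL$, and let $\alpha(\cL)$ be the limit of $-\langle\log\|e\|\rangle/T$ along a fixed ultrafilter with $r\to\infty$. By~(\ref{jensen}), this does not depend on the choices, and
\begin{equation}\label{crit}\alpha(\cL)\geq0\text{ if }\Phi^*\cL\text{ has a holomorphic section }\sigma\not\equiv0\text{ with }\langle\log^+\|\sigma\|\rangle=o(T).\end{equation}
In particular $\alpha$ is non-negative on effective divisors. It is additive and compatible with pull-backs, and $\alpha(H)=1$. Since $H$ is big, it follows that $\alpha$ is finite and depends only on numerical classes.

If $\cM\subset\Omega_{Y_l}^{\otimes m}$, contraction with suitable vectors $\partial\Phi/\partial a_i$ gives a non-zero section of $\Phi^*\cM^{-1}$. By~(\ref{taut}) and~(\ref{crit}), $\alpha(\cM)\leq0$. Next, $V\circ\Phi$ is holomorphic wherever $\Phi:\mathcal D\dashrightarrow Y_l$ is. So the rational section $1$ of $\cO(-D_l)$ pulls back to a holomorphic one, with norm comparable to $\max(1,\|V\circ\Phi\|)$. Thus $\alpha(D_l)\leq0$.

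Finally, let $F_0$ be the coordinate that defines $H$. The function $F_0^{kR}\,g_k\circ\Phi$ is the Wronskian of the holomorphic functions $F_0^k\,f_i\circ\Phi$ with respect to $u\,\partial/\partial a_0$. Hence the rational section $1$ of $\cO(kRH-Z_k)$ pulls back to a holomorphic one. Its norm is at most a constant times $\max(1,|\det(f_i^{-1}V^{j-1}\cdot f_i)|\circ\Phi)$. Each non-zero entry of this determinant is a product of logarithmic derivatives along $V$. By~(\ref{logder}) and~(\ref{crit}), $\alpha(Z_k)\leq kR$.
\end{proof}

\section{Recovering the first integral}\label{sec:end}

We now show that the counterexample of Section~\ref{sec:min} does not exist. For small $\epsilon>0$, set
$$\deg\cL=\alpha(\cL)+\epsilon\,H^{d-1}\cdot\cL.$$
From now on, implicit constants may depend on $(M,V)$ but \emph{not on $\epsilon$}. Once $\epsilon$ is fixed, the numbers $h$ and $h'$ below are taken as large as needed.

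The intersection number with $H^{d-1}$ may be computed after pushing forward to $Y_0$. There, $D_l$ becomes the polar divisor of $V$, and $\Omega_{Y_0}$ embeds in a sum of copies of a power of $H$. So $\deg$ has cost $c\lesssim\epsilon$. The multiplicity of a divisor at a point is at most its projective degree, so the width satisfies $\lambda\leq1/\epsilon$. Moreover $H^{d-1}\cdot Z_k\lesssim R^2$. By Proposition~\ref{alpha} we can choose $k$, depending on $\epsilon$, such that
\begin{equation}\label{small}\deg Z_k\lesssim\epsilon w_k.\end{equation}

\subsection{The width of $M$} By Proposition~\ref{full} and the absence of quotients, $K$ itself is full. Hence there is a complete system $U=H^0(Y_l,\cL)$, with $h=\deg\cL$ arbitrarily large, such that
\begin{equation}\label{big}\dim U\gtrsim(\lambda h)^d.\end{equation}
Its weights lie in an interval of length at most the degree of $\cL$ on a general fiber of $Y_l\to P$, which is at most $H^{d-1}\cdot\cL\leq h/\epsilon$.

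The restriction of $U$ to a general member of $|H|$ has dimension at most $(h/\epsilon+1)^{d-1}$. Since $\alpha(H)=1$ and $\alpha(\cL)\leq h$, no non-zero section vanishes on more than $h$ such members. Thus $\dim U\leq(h+1)(h/\epsilon+1)^{d-1}$. With~(\ref{big}), this gives $(\epsilon\lambda)^d\lesssim\epsilon$, and so
\begin{equation}\label{gap1}\epsilon\lambda\to0\quad\text{as }\epsilon\to0.\end{equation}

\subsection{The functions of weight zero on $M\times M$} Let $K_*\subset\C(M\times M)$ be the field of invariants of the diagonal action of $\C^*$. It is the function field of $P\times P\times\CP^1$, the last coordinate being $z_1/z_2$, and it has dimension $2d-1$.

Let $N_0$ be the blow-up of $Y_0\times Y_0$ along $\{z_1=z_2=0\}$ and $\{z_1=z_2=\infty\}$. Given $N_l$, take the graph of its birational map to $Y_{l+1}\times Y_{l+1}$, blow up the pull-back of the fractional ideal $\cO+V_1\cdot\cO+V_2\cdot\cO$ of $N_l$, and resolve the singularities functorially. This defines a tower $(N_l)$ for $G$, $V_1$ and $V_2$. It is symmetric in the two factors, and $N_l$ coincides with $Y_l\times Y_l$ near general slices $Y_l\times\{y\}$ and $\{x\}\times Y_l$. It carries two degrees.
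\begin{itemize}
\item The sum $\deg_N$ of the degrees of the restrictions to two general slices, one of each kind. The slices have trivial normal bundle, so its cost is at most $2c$. We write $h_N$ for its height.
\item The degree $\omega$ on a general fiber of $N_l\to P\times P\times\CP^1$. This fiber is a rational curve with trivial normal bundle, and it avoids the centers of $N_l\to N_0$. The cost of $\omega$ is therefore $\lesssim1$.
\end{itemize}

The width of $\deg_N$ is at most $\lambda$. Indeed, let a line bundle have degrees $h_1$ and $h_2$ on the slices. Restricting to finitely many general slices $\{x\}\times Y_l$, we see that its non-zero sections have order at most $\lambda h_2$ along a general $Y_l\times\{y\}$. Their leading coefficients along this slice have order at most $\lambda h_1$ at a general point of it. Hence
$$\lambda_*=\sup\{\ord W/h_N(W)\;:\;W\subset K_*,\ \dim W\geq2\}$$
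satisfies $0<\lambda_*\leq\lambda$.

\begin{lemma}\label{narrow} $\lambda_*^{2d-1}\lesssim\epsilon\lambda^{2d}$. In particular, $\lambda_*/\lambda\to0$ as $\epsilon\to0$.
\end{lemma}
\begin{proof} Consider the degree $\deg'=\deg_N+\omega/\lambda_*$. A complete system $H^0(N_l,\cL')$ has the form
$$\bigoplus_{0\leq j\leq\omega(\cL')}z_1^jW_j,\qquad W_j\subset K_*,\quad h_N(W_j)\leq\deg_N\cL'\ \text{ if }W_j\neq0.$$
Differentiating an element with respect to $z_1$, over $K_*$, as many times as its degree in $z_1$, we see that its order at a general point is at most $\omega(\cL')+\lambda_*\deg_N\cL'=\lambda_*\deg'\cL'$. On the other hand, $\omega$ vanishes on the moving parts of systems contained in $K_*$. So $\deg'$ has width exactly $\lambda_*$. Its cost is $\lesssim\epsilon+1/\lambda_*\lesssim1/\lambda_*$, and Proposition~\ref{full} applies to it.

By Lemma~\ref{product}, one of $K_1$, $K_2$ and $\C(M\times M)$ is full for $\deg'$. In the first two cases, multiplying a system by its image under the exchange of the factors shows that $\C(M\times M)$ is full as well. We get a complete system of arbitrarily large degree $h'=\deg'\cL'$ and of dimension $\gtrsim(\lambda_*h')^{2d}$. Since $\omega(\cL')\leq\lambda_*h'$, one of its pieces $W\subset K_*$ satisfies
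$$\dim W\gtrsim(\lambda_*h')^{2d-1},\qquad h_N(W)\leq h'.$$

Multiply $W$ by the span of the functions $z^jg_k^i$ of the first factor, for $0\leq j<w_k$ and $0\leq i\leq h'/(\epsilon w_k)$. These functions have at least $h'/\epsilon$ different weights. By~(\ref{small}), the product has $h_N\lesssim h'$ when $h'$ is large. As the width of $\deg_N$ is at most $\lambda$,
$$(\lambda_*h')^{2d-1}h'/\epsilon\lesssim(\lambda h')^{2d}.$$
This is the first assertion. The second follows from~(\ref{gap1}).
\end{proof}

\subsection{The diagonal} We will contradict Lemma~\ref{narrow} by proving that $\lambda_*\gtrsim\lambda$. Let $U$ be the system of~(\ref{big}), and let $m=\lfloor\theta\lambda h\rfloor$ for a small constant $\theta$ to be chosen. Call an element of $U\otimes U$ \emph{flat} if it vanishes to order at least $m$ along the diagonal. By~(\ref{diag}) and~(\ref{big}), the flat elements have codimension at most $C\theta^d\dim(U\otimes U)$, with $C$ independent of $\theta$.

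The diagonal action of $\C^*$ preserves flatness and splits $U\otimes U$ into at most $3h/\epsilon$ weight spaces. Those of dimension less than $\epsilon\dim(U\otimes U)/(12h)$ make up at most a quarter of the total dimension. Those in which the flat elements have relative codimension greater than $2C\theta^d$ make up at most a half. So there is a weight space $W$ in which the flat elements have codimension at most $2C\theta^d\dim W$ and which, by Lemma~\ref{narrow}, satisfies
$$\dim W\gtrsim\epsilon\lambda^{2d}h^{2d-1}\gtrsim(\lambda_*h)^{2d-1}.$$
Up to a factor $W$ lies in $K_*$, so $\ord W\leq2\lambda_*h$. By Lemma~\ref{det} with $\rho=1$, the number $J=\jet W$ satisfies $\lambda_*h\lesssim J\leq2\lambda_*h$. Hence
$$r=\binom{J+2d-1}{2d-1}\gtrsim\dim W.$$
These constants do not depend on $\theta$. We fix $\theta$, independently of $\epsilon$, so that the flat elements of $W$ have codimension at most $r/2$. By Lemma~\ref{narrow}, $J\leq m/2$ when $\epsilon$ is small.

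Consider the $r\times r$ minors of the matrix of $J$-jets of $W$, in a basis that extends a basis of the flat elements. Each minor involves at least $r/2$ flat elements, so it vanishes along the diagonal to order at least $(m-J)r/2\geq rm/4$.

On $Y_l\times Y_l$, the vector field generating the diagonal action vanishes only in codimension at least two. The determinant of the conormal sheaf of its orbits is thus the canonical bundle. By~(\ref{wronsk}), the minors span a non-zero subspace of $H^0(Y_l,\mathcal A)\otimes H^0(Y_l,\mathcal A)$, where
$$\mathcal A=\cL^r\otimes(\det\Omega_{Y_l})^{rJ/2d},\qquad\deg\mathcal A\leq r(h+Jc/2)\lesssim rh.$$
The \emph{whole} torus $G$ preserves $W$ and $K_*$, and hence preserves this subspace. Let $\sigma$ be an eigenvector in it. Its restrictions to the slices $Y_l\times\{y\}$ all belong to one weight space $U_0$ of $H^0(Y_l,\mathcal A)$. For general $y$, the restriction is non-zero and vanishes at $y$ to order at least $rm/4$. Up to a factor, $U_0$ consists of functions of weight zero on the first factor, so it lies in $K_*$. Therefore
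$$\lambda_*\geq\frac{rm/4}{\deg\mathcal A}\gtrsim\theta\lambda.$$
For small $\epsilon$ this contradicts Lemma~\ref{narrow}. Theorem~\ref{main} is proved.

\subsection{The corollaries} For Corollary~\ref{cor:poly}, write the function of Theorem~\ref{main} as $f=Q_1/Q_0$, with $Q_0$ and $Q_1$ coprime quasihomogeneous polynomials. We may suppose that $Q_0$ is not constant. Indeed, if $V\cdot f=0$ we may replace $f$ by $1/f$, and if $V\cdot f=1$ then $f$ has negative weight. From
$$Q_0\,V\cdot Q_1-Q_1\,V\cdot Q_0=(V\cdot f)Q_0^2$$
we see that $Q_0$ divides $V\cdot Q_0$, so $\{Q_0=0\}$ is invariant. The quotient is a polynomial of weight $w$. If there is no monomial of this weight, $V\cdot Q_0=0$.

For Corollary~\ref{cor:simp}, write $V=\sum_{j\geq0}V^{(j)}$, with $V^{(j)}$ of weight $w-j$. For $\eta\neq0$, the vector field $\sum\eta^jV^{(j)}$ is conjugate to a constant multiple of $V$, so its solutions are meromorphic in $\C$. Its local flow is holomorphic in $t$, the initial condition and $\eta$ near $t=\eta=0$. By Rothstein's theorem (see~\cite{siu}), a function holomorphic on $T\times\Delta$ that extends meromorphically to $\{a\}\times\C$ for almost every $a\in T$ extends meromorphically to $T\times\C$. Restricting to $\eta=0$, the solutions of $V^{(0)}$ are meromorphic in $\C$, and Theorem~\ref{main} applies.

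\end{document}
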